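\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\title{On the singularities of measures with density bounds in codimension one}
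\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the local structure of the support of a Radon measure on $\R^{n+1}$ whose $n$-dimensional density ratio or doubling ratio converges at a H\"older rate. The ratios may be computed on balls or on H\"older varying ellipses, and no flatness is assumed. Near every point, the support is the image of a hyperplane or of the Kowalski--Preiss cone under a $C^{1,\gamma}$ diffeomorphism, and every closed set of this form occurs. In particular, the singular set is either empty or a $C^{1,\gamma}$ submanifold of dimension exactly $n-3$. For density ratios our exponents are optimal up to the endpoints, and the exponent of the singular set is twice that of the regular set. Without a rate of convergence, the same local description holds with bi-H\"older maps.
\end{abstract}

\section{Introduction}

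Let $\mu$ be a Radon measure on $\R^{n+1}$ with support $\Sigma$, and let $\omega_n$ be the volume of the unit ball of $\R^n$. We ask what $\Sigma$ can look like if $\mu$ gives small balls centered on $\Sigma$ nearly the mass that an $n$-plane would. Preiss \cite{Pre87} proved that if $\mu(B(X,r))/(\omega_nr^n)$ has a positive and finite limit as $r\to0$ at almost every point, then $\mu$ is rectifiable. When the convergence is uniform, one expects information at every point. However, even the exact identity
\begin{equation}\label{uniform}
\mu(B(X,r))=\omega_nr^n,\qquad X\in\Sigma,\ r>0,
\end{equation}
allows singularities. For $n\ge3$, write the points of $\R^{n+1}$ as $(u,w)\in\R^{n-3}\times\R^4$, with $w=(v,y)\in\R^3\times\R$, and set
$$q(w)=y^2-|v|^2,\qquad \cC=\{(u,w):q(w)=0\}.$$
By a \emph{model} we mean a hyperplane or, if $n\geq3$, the image of $\cC$ under a rigid motion. Kowalski and Preiss \cite{KP87} showed that the nonzero solutions of \eqref{uniform} are exactly the surface measures of models.

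The regularity theory for approximate solutions of \eqref{uniform} began with Kenig and Toro \cite{KT99} and David, Kenig and Toro \cite{DKT01}. The latter proved that a H\"older rate of convergence makes $\Sigma$ a $C^{1,\gamma}$ hypersurface, under a flatness assumption that excludes $\cC$. Preiss, Tolsa and Toro \cite{PTT09} proved $C^{1,\gamma}$ regularity outside a closed null set, in any codimension and without that assumption. This singular set has dimension at most $n-3$, by work of Badger and Lewis \cite{BL15} in codimension one and of Nimer \cite{Ni18} in general. For $n=3$, where $\cC$ has an isolated vertex, Lewis \cite{Le13} parametrized $\Sigma\subset\R^4$ near a singular point by $\cC$. For $n\geq4$, to our knowledge, it has not been known whether the singular set is rectifiable, or whether tangent measures at its points are unique.

We answer these questions in the anisotropic setting of Casey, Goering, Toro and Wilson \cite{CGTW} and Tejeda \cite{Te25}. Let $X\mapsto\Lambda(X)$ be a continuous map from $\R^{n+1}$ to the symmetric positive definite matrices, and let
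$$B_\Lambda(X,r)=X+\Lambda(X)B(0,r),\qquad \Theta_\Lambda(X,r)=\frac{\mu(B_\Lambda(X,r))}{\omega_nr^n}.$$
Let $\vartheta$ be a nondecreasing function with $\vartheta(0+)=0$. We consider the \emph{density condition}
\begin{equation}\label{density}
|\Theta_\Lambda(X,r)-1|\le C_K\vartheta(r),
\end{equation}
and the weaker \emph{doubling condition}
\begin{equation}\label{doubling}
\left|\frac{\mu(B_\Lambda(X,tr))}{\mu(B_\Lambda(X,r))}-t^n\right|\le C_K\vartheta(r),\qquad \tfrac12\le t\le1.
\end{equation}
Each is required for every compact set $K$, all $X\in\Sigma\cap K$ and all $r\le r_K$. Tejeda \cite{Te25} proved that if $\Lambda$ is H\"older continuous and \eqref{doubling} holds with $\vartheta(r)=r^\alpha$, then $\Sigma$ is a $C^{1,\gamma}$ hypersurface outside a closed set of dimension at most $n-3$.

\begin{definition}
A closed set $\Sigma$ is \emph{locally equivalent to a model}, in a given class of homeomorphisms, if for every $X\in\Sigma$ there are a model $M$ and a homeomorphism $\Phi:U'\to U$ in that class, between open subsets of $\R^{n+1}$, with $X\in U$ and $\Phi(M\cap U')=\Sigma\cap U$. The \emph{singular set} $\cS$ consists of those $X\in\Sigma$ for which some subsequential limit of $(\Sigma-X)/r$, as $r\to0$, is not a hyperplane.
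\end{definition}

Our main result characterizes the supports of H\"older doubling measures.

\begin{theorem}\label{thm1}
For a nonempty closed set $\Sigma\subset\R^{n+1}$ the following are equivalent.
\begin{enumerate}[(i)]
\item For some $\alpha,\beta\in(0,1)$ and some locally $\beta$-H\"older $\Lambda$, the set $\Sigma$ is the support of a Radon measure that satisfies \eqref{doubling} with $\vartheta(r)=r^\alpha$.
\item For some $\gamma\in(0,1)$, the set $\Sigma$ is locally equivalent to a model by $C^{1,\gamma}$ diffeomorphisms.
\end{enumerate}
\end{theorem}

The next theorem gives the exponents.

\begin{theorem}\label{thm2}
Let $\alpha,\beta\in(0,1)$ and $a=\min\{\alpha,\beta\}$. Suppose that $\Lambda$ is locally $\beta$-H\"older and that $\mu$ satisfies \eqref{density} with $\vartheta(r)=r^\alpha$.
\begin{enumerate}[(i)]
\item For every $\gamma<a/2$, $\Sigma$ is locally equivalent to a model by $C^{1,\gamma}$ diffeomorphisms.
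\item The set $\cS$ is either empty or a closed $(n-3)$-dimensional submanifold without boundary, of class $C^{1,\gamma}$ for every $\gamma<a$.
\item At every point of $\Sigma$, the tangent measure of $\mu$ is unique up to a constant factor.
\end{enumerate}
If \eqref{doubling} is assumed instead of \eqref{density}, the same holds with $a/(1+a)$ in place of $a$.
\end{theorem}

The local topology of $\Sigma$ does not depend on having a rate.

\begin{theorem}\label{thm3}
Suppose that $\Lambda$ is continuous and that $\mu$ satisfies \eqref{doubling} for some $\vartheta$, which may depend on $K$. Then $\Sigma$ is locally equivalent to a model by homeomorphisms that, together with their inverses, are H\"older continuous with every exponent less than $1$. They carry the singular set of the model onto $\cS$.

If \eqref{density} holds with $\vartheta(r)=|\log r|^{-p}$ for some $p>2$, and $\Lambda$ locally has modulus of continuity $C\vartheta$, then these maps can be taken to be $C^1$ diffeomorphisms.
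\end{theorem}

As a consequence, the flatness assumption of \cite{DKT01} and \cite{Te25} can be replaced by a topological one.

\begin{corollary}\label{cor}
Suppose that $\Lambda$ is continuous and \eqref{doubling} holds. If $\Sigma$ is a topological manifold, or if $n\geq 3$ and $\cH^{n-3}(\cS)=0$, then $\cS=\varnothing$.
\end{corollary}

\begin{remark}
The thresholds $a/2$ and $a$ cannot be replaced by larger functions of $a$. For the first, surface measure on the graph of any $C^{1,a/2}$ function satisfies \eqref{density} with $\Lambda=\mathrm{Id}$ and $\vartheta(r)=r^a$, because areas and distances depend quadratically on the slope over the tangent plane. For the second, let $n\geq4$ and $\Phi(u,w)=(u,w+\psi(u))$, where $\psi$ is any $C^{1,a}$ map. The push-forward of $\cH^n\mres\cC$ by $\Phi$ satisfies the hypotheses of Theorem \ref{thm2} with $\Lambda=(D\Phi\,D\Phi^T)^{1/2}\circ\Phi^{-1}$ and $\alpha=\beta=a$. Its singular set is the graph of $\psi$.
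\end{remark}

\begin{remark}
We do not prove the endpoint cases of Theorem \ref{thm2}, and we do not claim that $a/(1+a)$ is optimal. We also do not treat higher codimension, where there are other singular models \cite{Ni22}.
\end{remark}

The arguments of \cite{KP87,DKT01,Le13,Te25} compare $\Sigma$ with a quadric obtained from moments of order at most two. We use instead the whole Gaussian potential of $\mu$, a tool that comes from the study of exactly uniform measures in \cite{Pre87,KiP02}. Its logarithm $G$ has bounded derivatives of all orders. If \eqref{uniform} holds up to an error $\ve$, then $G=O(\ve)$ on $\Sigma$. The proof has three steps.
\begin{enumerate}
\item[Step 1.] Where $\Sigma$ is flat, a Harnack inequality for the maximum of $G$ along normal lines gives a uniformly smooth hypersurface within about $\sqrt\ve$ of $\Sigma$.
\item[Step 2.] Near $\cS$, the Morse lemma applies to $G$ in the transverse variables. Since $\cS$ has no holes, all the critical values are $O(\ve)$. Removing them gives a smooth image of $\cC$ that moves only by about $\ve$ from one scale to the next.
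\item[Step 3.] These approximations are glued together, and are then carried to $\Sigma$ by the flow of a vector field.
\end{enumerate}
The last step combines the deformation method of Moser \cite{Mo65} with the idea of Reifenberg's parametrization \cite{Rei60}. A Reifenberg theorem for a different family of singular cones is due to David, De Pauw and Toro \cite{DDT08}.

Section \ref{prelim} collects the qualitative facts we need, and Section \ref{moments} introduces $G$. Sections \ref{flat} and \ref{singular} carry out Steps 1 and 2. Section \ref{flow} contains Step 3 and the proofs of Theorems \ref{thm2} and \ref{thm3}. Theorem \ref{thm1} is proved in Section \ref{converse}.

\section{Preliminaries}\label{prelim}

Convergence of closed sets is always local Hausdorff convergence. We write $\Sing M$ for the singular set of a model $M$. It is empty for a hyperplane, and $\Sing\,\cC=\R^{n-3}\times\{0\}$. We set
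$$T_{X,r}(Z)=\Lambda(X)^{-1}\frac{Z-X}{r},\qquad \Sigma_{X,r}=T_{X,r}(\Sigma),$$
and denote push-forward measures by $T_{X,r}[\mu]$.

\subsection{Almost uniform measures}

\begin{theorem}[Kowalski, Preiss \cite{KP87}]\label{KP}
A nonzero Radon measure on $\R^{n+1}$ satisfies \eqref{uniform} if and only if it equals $\cH^n\mres M$ for a model $M$.
\end{theorem}

\begin{definition}
Let $0<\ve<1/10$ and $L=\log(1/\ve)$. A Radon measure $\nu$ with $0\in\spt(\nu)$ is \emph{$\ve$-uniform} if
$$\left|\frac{\nu(B(Y,\rho))}{\omega_n\rho^n}-1\right|\le\ve\qquad\text{for }Y\in\spt(\nu)\cap B(0,L),\quad \ve\le\rho\le L.$$
Let $\ve(r)>0$ be nondecreasing, with $\ve(0+)=0$ and $\ve(2r)\le2\ve(r)$ for small $r$. We say that $\mu$ has \emph{defect} $\ve(\cdot)$ on $K$ if, for all small $r$ and all $X\in\Sigma\cap K$, some positive multiple $\nu_{X,r}$ of $T_{X,r}[\mu]$ is $\ve(r)$-uniform.
\end{definition}

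\begin{lemma}\label{defect}
Let $K$ be compact, and let $\Lambda$ have modulus of continuity $C\vartheta$ near $K$.
\begin{enumerate}[(i)]
\item If \eqref{doubling} holds, then $\mu$ has some defect on $K$. If $\vartheta(r)=r^a$, it has defect $r^b$ for all $0<b<a/(1+a)$.
\item If \eqref{density} holds with $\vartheta(r)=r^a$, then $\mu$ has defect $r^b$ for all $0<b<a$. If it holds with $\vartheta(r)=|\log r|^{-p}$, then $\mu$ has defect $|\log r|^{-p'}$ for all $0<p'<p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\in\Sigma$ satisfy $|T_{X,r}Y|<L$. The set $Y+\Lambda(X)B(0,\rho)$ lies between the two ellipses $B_\Lambda(Y,(1\pm C\vartheta(CLr))\rho)$. Under \eqref{density}, the measure $r^{-n}T_{X,r}[\mu]$ is therefore $\ve$-uniform once $C\vartheta(CLr)\le\ve$. This gives (ii).

For (i), fix $\eta\in(0,1)$, let $\ve$ be small, and put $R=r\ve^{-1-\eta}$. Applying \eqref{doubling} at most $CL$ times, we get
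$$\left|\log\frac{\Theta_\Lambda(Y,\rho)}{\Theta_\Lambda(Y,R)}\right|\le CL\vartheta(R),\qquad \ve r/2\le\rho\le 2Lr.$$
Moreover, $B_\Lambda(Y,R)$ lies between the ellipses $B_\Lambda(X,(1\pm\kappa)R)$, where $\kappa=C(\vartheta(R)+Lr/R)$. So \eqref{doubling} also gives
$$\left|\log\frac{\Theta_\Lambda(Y,R)}{\Theta_\Lambda(X,R)}\right|\le C\big(\vartheta(2R)+L\ve^{1+\eta}\big).$$
Thus $r^{-n}\Theta_\Lambda(X,R)^{-1}T_{X,r}[\mu]$ is $\ve$-uniform once $CL\vartheta(2r\ve^{-1-\eta})\le\ve$. This holds if $\ve=\ve(r)$ tends to $0$ slowly enough. If $\vartheta(r)=r^a$, it holds for $\ve=r^b$ when $a(1-b-b\eta)>b$, and we can take $\eta$ as small as we wish.
\end{proof}

From now until the end of Section \ref{gluing}, $\Lambda$ is continuous and $\mu$ has defect $\ve(\cdot)$ on a closed ball $K$ centered at a point $X_0\in\Sigma$. All constructions take place over a smaller concentric ball, which we omit from the notation, and at sufficiently small scales. Constants may depend on $\mu$, $\Lambda$ and $K$, but not on the point or the scale. The symbol $o(1)$ denotes a quantity that tends to $0$ with the scale, uniformly in the point.

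\begin{lemma}\label{compactness}
If $X_j\in\Sigma$ and $r_j\to0$, then along a subsequence $\nu_{X_j,r_j}\rightharpoonup\cH^n\mres M$ and $\Sigma_{X_j,r_j}\to M$, where $M$ is a model containing $0$.
\end{lemma}

\begin{proof}
The upper mass bounds give a weakly convergent subsequence, and the lower mass bounds give convergence of the supports. The limit satisfies \eqref{uniform}, so Theorem \ref{KP} applies.
\end{proof}

In this situation, if $Y_j\in\Sigma$, $T_{X_j,r_j}Y_j\to Y$ and $t_j\to t>0$, then the continuity of $\Lambda$ gives
\begin{equation}\label{recenter}
\Sigma_{Y_j,t_jr_j}\to(M-Y)/t.
\end{equation}

\subsection{Flatness of the support and of the singular set}

The next lemma says that singular points neither appear nor disappear in a blow-up. The persistence of flatness used in its proof is a familiar argument; see \cite{Le13,BL15}.

\begin{lemma}\label{singconv}
The set $\cS$ is closed. If $X_j\in\Sigma$, $r_j\to0$ and $\Sigma_{X_j,r_j}\to M$, then $T_{X_j,r_j}(\cS)\to\Sing M$.
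\end{lemma}

\begin{proof}
The models through $0$ form a compact metrizable space, and the function $M\mapsto\min\{1,\dist(0,\Sing M)\}$ is continuous on it. Let $\sigma(X,r)$ be the value of this function at a model nearest to $\Sigma_{X,r}$. Lemma \ref{compactness} and \eqref{recenter} imply the following two statements.
\begin{enumerate}[(a)]
\item $\sigma(X,tr)=\min\{1,\sigma(X,r)/t\}+o(1)$ for $\frac12\le t\le1$.
\item If $\sigma(X,r)\le\frac12$, there is $X'\in\Sigma$ with $|T_{X,r}X'|\le\sigma(X,r)+o(1)$ and $\sigma(X',r/2)=o(1)$.
\end{enumerate}
Note also that $X\notin\cS$ if and only if $\sigma(X,r)\to1$ as $r\to0$.

Let $0<\delta<\frac12$. Suppose that $\sigma(X,r)\geq\delta$, with $r$ so small that the error in (a) is at most $\delta/2$ at all scales up to $r$. By induction, $\sigma(X,2^{-k}r)\geq\delta$ for all $k$. The lower limit $l$ of this sequence satisfies $l\geq\min\{1,2l\}$, so $l=1$. By (a), $X\notin\cS$. We have shown that
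\begin{equation}\label{sigma}
\sigma(X,r)=o(1)\qquad\text{for }X\in\cS.
\end{equation}
By \eqref{recenter}, every limit of points of $T_{X_j,r_j}(\cS)$ therefore lies in $\Sing M$. In particular, if $Y_j\in\cS\setminus\{X\}$ and $Y_j\to X$, then a blow-up at $X$ with radii $|Y_j-X|$ has a singular point. So $\cS$ is closed.

Conversely, let $Y\in\Sing M$, and choose $Y_j\in\Sigma$ with $T_{X_j,r_j}Y_j\to Y$. Then $\sigma(Y_j,r_j)\to0$. Iterating (b), we find numbers $\delta_j\to0$ and points $Y_j^k\in\Sigma$, with $Y^0_j=Y_j$, such that
$$\sigma(Y_j^k,2^{-k}r_j)\le\delta_j,\qquad |Y_j^{k+1}-Y_j^k|\le\delta_j2^{-k}r_j,\qquad k\geq0.$$
The limit $Y_j'=\lim_kY_j^k$ lies within $2\delta_j2^{-k}r_j$ of $Y_j^k$. By Lemma \ref{compactness} and \eqref{recenter}, for large $j$ we have $\sigma(Y_j',2^{-k}r_j)\le\frac12$ for all $k$. Hence $Y_j'\in\cS$, and $T_{X_j,r_j}Y_j'\to Y$.
\end{proof}

A closed set $F$ is \emph{$(k,\delta)$-flat} in $B(X,r)$ if there is a $k$-plane $P$ through $X$ such that $F\cap B(X,r)$ lies within $\delta r$ of $P$, and $P\cap B(X,r)$ lies within $\delta r$ of $F$. Lemmas \ref{compactness} and \ref{singconv} give the following.

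\begin{corollary}\label{flatness}
For every $\delta>0$ there is $A$ such that, for all small $r$,
\begin{enumerate}[(i)]
\item $\Sigma$ is $(n,\delta)$-flat in $B(X,r)$ if $X\in\Sigma$ and $\dist(X,\cS)\geq Ar$;
\item $\cS$ is $(n-3,\delta)$-flat in $B(X,r)$ if $X\in\cS$.
\end{enumerate}
\end{corollary}

\begin{theorem}[Reifenberg \cite{Rei60}; see {\cite[Theorem 1.1]{DT12}}]\label{reifenberg}
For every $\kappa>0$ there is $\delta>0$ with the following property. Let $F\subset\R^{n+1}$ be closed, with $0\in F$, and suppose that $F$ is $(k,\delta)$-flat in $B(X,r)$ for all $X\in F\cap B(0,10)$ and $r\le10$. Let $P$ be a corresponding plane for $B(0,10)$. Then there is a homeomorphism $\psi$ of $\R^{n+1}$ with $|\psi-\mathrm{id}|\le\kappa$ and $\psi(P)\cap B(0,1)=F\cap B(0,1)$.
\end{theorem}

The case $k=0$ is trivial. We use two consequences, both after rescaling. For $\kappa<\rho<1-\kappa$, the set $\psi(P\cap\overline{B(0,\rho)})$ is a connected subset of $F$ that contains $F\cap B(0,\rho-\kappa)$. By Brouwer's fixed point theorem, its orthogonal projection to $P$ covers $P\cap B(0,\rho-\kappa)$.

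\subsection{Bounded families of smooth functions}

For nonnegative bounded quantities we write
$$A\preceq B\qquad\text{if}\qquad A\le C_\eta B^{1-\eta}\ \text{ for every }\eta\in(0,1).$$
A family of smooth functions on balls or boxes of a fixed size is \emph{bounded} if it is bounded in $C^k$ for every $k$. For a bounded family, the interpolation inequality $\|g\|_{C^k}\le C\|g\|_\infty^{1-k/N}\|g\|_{C^N}^{k/N}$ gives
\begin{equation}\label{interp}
\|g\|_{C^k}\preceq\|g\|_\infty\qquad\text{for every }k.
\end{equation}
We call $g$ \emph{$\delta$-small} if $\|g\|_{C^k}\preceq\delta$ for every $k$. For a function of a point $Z$ and a scale $s$, these terms refer, near $(X,r)$, to the rescaled variables $T_{X,r}Z$ and $s/r$.

The implicit function theorem and the Morse lemma with parameters produce bounded families when applied to bounded, uniformly nondegenerate ones. We also need the following case of the smooth division theorem.

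\begin{theorem}[Malgrange, Mather; see \cite{Ma68}]\label{division}
Every smooth function $g(p,v,y)$, where $p$ is a Euclidean parameter, can be written as
$$g=(y^2-|v|^2)H(p,v,y)+R_0(p,v)+yR_1(p,v),$$
where $H$, $R_0$ and $R_1$ are smooth and depend linearly and continuously on $g$ in the $C^\infty$ topology.
\end{theorem}

\section{Moment estimates}\label{moments}

Let $\nu$ be $\ve$-uniform, and let $L=\log(1/\ve)$. Define
$$G_\nu(x)=\log\left((2\pi)^{-n/2}\int_{B(0,L)}e^{-|x-\xi|^2/2}\,\de\nu(\xi)\right).$$
Let $\pi_x$ be the probability measure on $B(0,L)$ proportional to $e^{-|x-\xi|^2/2}\de\nu(\xi)$. Differentiating under the integral, we see that $x+\nabla G_\nu(x)$ is the mean of $\pi_x$, that
\begin{equation}\label{cov}
\mathrm{Id}+\nabla^2G_\nu(x)=\mathrm{Cov}(\pi_x),
\end{equation}
and that $\nabla^3G_\nu(x)$ is the tensor of centered third moments of $\pi_x$. For a model $M$ we define $G_M$ in the same way, integrating with respect to $\cH^n$ over all of $M$.

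\begin{lemma}\label{potential}
Fix $R\geq1$, and let $\ve$ be small depending on $R$.
\begin{enumerate}[(i)]
\item The functions $G_\nu$ form a bounded family on $B(0,R)$. If $\nu_j$ is $\ve_j$-uniform, $\ve_j\to0$ and $\nu_j\rightharpoonup\cH^n\mres M$, then $G_{\nu_j}\to G_M$ in $C^\infty_{\mathrm{loc}}$.
\item On $\spt(\nu)\cap B(0,R)$,
\begin{equation}\label{identities}
|G_\nu|\le C\ve,\qquad \big|\Delta G_\nu+|\nabla G_\nu|^2+1\big|\le C\ve.
\end{equation}
\item If $x,\tilde x\in B(0,R)$ and $\ell$ is an affine function with bounded coefficients, then $\int\ell^2\de\pi_x\preceq\int\ell^2\de\pi_{\tilde x}$.
\item If $M$ is a hyperplane, then $G_M=-\frac12\dist(\cdot,M)^2$. For small $|w|$ we have $G_\cC(u,w)=q(w)U(w)$, where $U$ is analytic and $U(0)=\frac14$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nu(B(0,1))\geq\omega_n/2$, and $\nu(B(0,\rho))\le2\omega_n\rho^n$ for $1\le\rho\le L$. These bounds control the Gaussian tails uniformly and give (i).

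Let $x\in\spt(\nu)\cap B(0,R)$. We compute integrals of functions of $|x-\xi|$ from the distribution function $\rho\mapsto\nu(B(x,\rho))$. The radii $\rho<\ve$ contribute $O(\ve^n)$, and the radii $\rho>L/2$ contribute $O(L^{n+2}e^{-L^2/8})=O(\ve)$. Comparison with Lebesgue measure on $\R^n$ then gives
$$e^{G_\nu(x)}=1+O(\ve),\qquad \int|x-\xi|^2\de\pi_x(\xi)=n+O(\ve).$$
Since $\Delta G_\nu+|\nabla G_\nu|^2=\int|x-\xi|^2\de\pi_x-(n+1)$, this proves (ii).

The density $\varphi=\de\pi_x/\de\pi_{\tilde x}$ is a bounded multiple of $e^{\langle x-\tilde x,\xi\rangle}$. By H\"older's inequality,
$$\int\ell^2\de\pi_x\le\left(\int\ell^2\de\pi_{\tilde x}\right)^{1-\eta}\left(\int\ell^2\varphi^{1/\eta}\de\pi_{\tilde x}\right)^{\eta},$$
and the last factor is at most $C_\eta$. This proves (iii).

The formula for a hyperplane is immediate. The function $G_\cC$ is analytic, independent of $u$, radial in $v$ and even in $y$. Near $w=0$ it is thus a power series in $|v|^2$ and $y^2$. It vanishes when these are equal, so it is divisible by $q$. For the measure $\pi_0$ associated with $\cC$, both $|v|^2$ and $y^2$ have mean $\frac32$. By \eqref{cov}, the quadratic part of $G_\cC$ is $\frac14(y^2-|v|^2)$.
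\end{proof}

The second estimate in \eqref{identities} is the Gaussian form of the trace identity of \cite{KP87,DKT01}.

\section{Smooth approximation away from the singular set}\label{flat}

Near a hyperplane the gradient of $G_\nu$ is small, so its zero set need not be smooth. We show that either $\Sigma$ is very close to a hyperplane, or this zero set consists of two smooth sheets and $\Sigma$ follows one of them.

\begin{proposition}\label{flatprop}
For every $\tau\in(0,\frac12)$ there is $A$ with the following property. Let $r$ be small, $X\in\Sigma$ and $\dist(X,\cS)\geq Ar$. Then there are Euclidean coordinates $(x',z)\in\R^n\times\R$, with origin within $\frac1{100}$ of $T_{X,r}X$, and a function $f$ on $\{|x'|\le1\}$ belonging to a bounded family, such that in the cylinder $\{|x'|\le1,\ |z|\le1\}$ the set $\Sigma_{X,r}$ meets every vertical line and satisfies
$$|z-f(x')|\le C\ve(r)^\tau.$$
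\end{proposition}

\begin{proof}
Write $\ve=\ve(r)$, $\nu=\nu_{X,r}$ and $G=G_\nu$. Let $\lambda(x)$ be the smallest eigenvalue of $\mathrm{Cov}(\pi_x)$. It is the minimum of $\int\ell^2\de\pi_x$ over affine functions $\ell$ with $|\nabla\ell|=1$. Choose coordinates in which a minimizer at the point $T_{X,r}X$ is the coordinate $z$, and in which this point has $x'=0$. Set
$$E^2=\lambda(T_{X,r}X)+\ve.$$

By Lemmas \ref{compactness} and \ref{singconv}, if $A$ is large and $r$ is small, then $\nu$ is as close as we wish to the surface measure of a hyperplane. Hence $E$ is as small as we wish, $\Sigma_{X,r}$ is close to $\{z=0\}$ in a large ball, and $G$ is close to $-z^2/2$ in $C^3(B(0,20))$. Let $\Sigma'$ be the part of $\Sigma_{X,r}$ in the cylinder $\{|x'|\le4,\ |z|\le1\}$. By Corollary \ref{flatness} and Theorem \ref{reifenberg}, $\Sigma'$ meets every vertical line of that cylinder. By Lemma \ref{potential}(iii),
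\begin{equation}\label{excess}
\int z^2\,\de\pi_x\preceq E^2,\qquad E^2\preceq\lambda(x)+\ve,\qquad x\in B(0,20).
\end{equation}

\medskip
\noindent\textit{Step 1: The maximum of $G$ on vertical lines.}
For $|x'|\le4$, the function $G(x',\cdot)$ has a unique critical point $z_*(x')$ in $[-2,2]$. Since $z_*$ is the mean of the coordinate $z$ under $\pi_{(x',z_*)}$, we have $|z_*|\preceq E$. Put $D(x')=G(x',z_*(x'))$. By Taylor's formula,
$$G=D(x')-\tfrac12\zeta^2,\qquad \zeta=(z-z_*(x'))\,k(x',z),$$
where $D$, $z_*$ and $k$ belong to bounded families, and $k$ and $\partial_z\zeta$ are close to $1$. By \eqref{identities},
\begin{equation}\label{zeta}
|\zeta^2-2D|\le C\ve\qquad\text{on }\Sigma'.
\end{equation}
In particular, $\tilde D:=D+C\ve$ is nonnegative on $\{|x'|\le4\}$, and $|z-z_*|\le C\tilde D^{1/2}$ on $\Sigma'$.

\medskip
\noindent\textit{Step 2: An upper bound for $D$.}
Let $m=\sup_{|x'|\le3}|D|$. By \eqref{interp}, $|\nabla D|\le C_\eta m^{1-\eta}$. So $|D|\geq m/2$ on some ball of radius $c_\eta m^\eta$ contained in $\{|x'|\le3\}$. If this radius is less than $\ve$, then $m\le C_\eta\ve\le C_\eta E^2$. Otherwise, the part of $\Sigma'$ above the ball has $\nu$-measure at least $c_\eta m^{n\eta}$. In that case \eqref{excess} and \eqref{zeta} give
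$$c_\eta m^{1+n\eta}\le\int_{\Sigma'}|D|\,\de\nu\le C\int_{\Sigma'}(z^2+z_*^2+\ve)\,\de\nu\preceq E^2.$$
As $\eta$ is arbitrary, $m\preceq E^2$. By \eqref{interp} and \eqref{zeta},
\begin{equation}\label{upper}
|\nabla^jD|\preceq E^2\ \text{ on }\{|x'|\le3\}\ \text{ for all }j\geq0,\qquad |z|\preceq E\ \text{ on }\Sigma'\cap\{|x'|\le3\}.
\end{equation}
Fix $\tau'\in(\tau,\frac12)$. If $E\le\ve^{\tau'}$, the proposition holds with $f=0$. We may therefore assume that
\begin{equation}\label{largeE}
\ve\le E^{2+\kappa},\qquad\text{where }\kappa=\min\{1,\tfrac1{\tau'}-2\}>0.
\end{equation}

\medskip
\noindent\textit{Step 3: A lower bound for $D$.}
Fix $|x'|\le2$, choose $x=(x',z)\in\Sigma'$, and let $\bar x=(x',z_*(x'))$. By \eqref{identities}, $\Delta G(x)+1\le C\ve$. The derivative $\partial_z\Delta G$ is a sum of centered third moments, each containing the coordinate $z$. The Cauchy--Schwarz inequality and \eqref{excess} thus give $|\partial_z\Delta G|\preceq E$. Hence
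\begin{equation}\label{trace}
\Delta G(\bar x)+1\le C\ve+C_\eta E^{1-\eta}\tilde D(x')^{1/2}.
\end{equation}
Using \eqref{cov}, write
$$\mathrm{Cov}(\pi_{\bar x})=\begin{pmatrix}\mathrm{Id}+H&b\\ b^T&e\end{pmatrix},\qquad H=\nabla_{x'}^2G(\bar x).$$
Then $\Delta G(\bar x)+1=\mathrm{tr}H+e$, and \eqref{excess} gives $|b|\preceq E$ and $e\preceq E^2$. Differentiating the definition of $D$ twice, we find
$$\nabla^2D(x')=H+\frac{bb^T}{1-e}.$$
So $|H|\preceq E^2$, by \eqref{upper}. Evaluating the covariance on the vector $(-b,1)$, which has length at least $1$, we obtain $e-|b|^2+b^THb\geq\lambda(\bar x)$. Therefore
$$\Delta D(x')\le\mathrm{tr}H+|b|^2+CE^3\le\Delta G(\bar x)+1-\lambda(\bar x)+CE^3.$$
By \eqref{excess}, $\lambda(\bar x)\geq c_\eta E^{2+\eta}-\ve$. Together with \eqref{largeE} and \eqref{trace}, this yields
$$\Delta D(x')\le-c_\eta E^{2+\eta}+CE^{2+\kappa}+C_\eta E^{1-\eta}\tilde D(x')^{1/2}.$$

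On the other hand, $\tilde D$ is nonnegative. Approximating its Laplacian by second differences with step $\rho=E^{3\eta}$, and using \eqref{upper} for the third derivatives, we get
$$\Delta D(x')\geq-C\rho^{-2}\tilde D(x')-C_\eta\rho E^{2-\eta}.$$
The last two inequalities imply
$$c_\eta E^{2+\eta}\le CE^{-6\eta}\tilde D(x')+C_\eta E^{1-\eta}\tilde D(x')^{1/2}+C_\eta\big(E^{2+2\eta}+E^{2+\kappa}\big).$$
Let $\eta\le\kappa/10$. If $E$ is less than some $E_\eta>0$, the last term can be absorbed, and we get $\tilde D(x')\geq c_\eta E^{2+7\eta}$. By \eqref{largeE}, after decreasing $E_\eta$,
\begin{equation}\label{lower}
D(x')\geq c_\eta E^{2+7\eta},\qquad |x'|\le2.
\end{equation}
We choose $A$ large and $r$ small so that $E<E_{\kappa/10}$. Then \eqref{lower} holds for every $\eta\le\kappa/10$. Indeed, when $E\geq E_\eta$ it follows from the case $\eta=\kappa/10$ by changing $c_\eta$.

\medskip
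\noindent\textit{Step 4: The two sheets.}
A derivative of $\sqrt D$ of order $j$ is a linear combination of terms $D^{1/2-i}\,\partial^{\alpha_1}D\cdots\partial^{\alpha_i}D$ with $i\le j$. By \eqref{upper} and \eqref{lower}, each term is $\preceq E$. So each of the equations $\zeta=\pm\sqrt{2D}$ defines a graph $z=f_\pm(x')$ over $\{|x'|\le2\}$, and the functions $f_\pm$ belong to a bounded family.

If $E$ is small, then \eqref{zeta}, \eqref{largeE} and \eqref{lower} show that $\zeta^2\geq D\geq\ve$ on $\Sigma'\cap\{|x'|\le2\}$. By Theorem \ref{reifenberg}, a connected subset of this set contains $\Sigma'\cap\{|x'|\le1\}$. On that subset $\zeta$ has constant sign. With the corresponding choice of $f_\pm$, \eqref{zeta} gives
$$|z-f_\pm(x')|\le C\big|\zeta\mp\sqrt{2D}\big|\le C\ve/\sqrt D\le C\sqrt\ve.\qedhere$$
\end{proof}

\section{Smooth approximation near the singular set}\label{singular}

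In this section $n\geq3$; for $n\le2$ the set $\cS$ is empty. We treat the scale $s$ as an additional variable.

For $X\in\cS$ and small $r$, Lemma \ref{compactness} and \eqref{sigma} give orthonormal coordinates $(u,w)$ for $T_{X,r}Z$ in which $\Sigma_{X,r}$ is $o(1)$-close to $\cC$ on compact sets. We put $t=s/r$, and call
$$Q_c(X,r)=\{(Z,s):|u|<c,\ |w|<c,\ |t-1|<c\}$$
the \emph{box of size $c$} at $(X,r)$. In such a box $\ve(s)$ is comparable to $\ve(r)$, and we write simply $\ve$.

\subsection{A defining function}

\begin{proposition}\label{singprop}
There are $c_1>0$ and a function $G(Z,s)$, bounded in the sense of Section \ref{prelim}, with the following properties in each box $Q_{c_1}(X,r)$, for $X\in\cS$ and small $r$.
\begin{enumerate}[(i)]
\item $|G|+|\partial_tG|\le C\ve$ at the points with $Z\in\Sigma$.
\item $G=q(\phi(u,w,t))$, where the maps $\phi(u,\cdot,t)$ are diffeomorphisms. These maps and their inverses belong to bounded families, as functions of all their variables. The set $\{\phi=0\}$ is a graph $w=w_*(u,t)$ with $w_*=o(1)$.
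\item In the box of half the size, for each $t$, every point of $\Sigma_{X,r}$ is within $C\sqrt\ve$ of $\{G=0\}$, and every point of $\{G=0\}$ is within $C\sqrt\ve$ of $\Sigma_{X,r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: Patching the potentials.}
For each dyadic radius, take a net of $\cS$ with that spacing. This gives pairs $(X_i,r_i)$ with $X_i\in\cS$, and a bounded partition of unity $\{\chi_i\}$ on $\{\dist(Z,\cS)<s\}$. The function $\chi_i$ is supported in $\{|Z-X_i|<Cr_i,\ r_i/2<s<2r_i\}$, and these sets have bounded overlap. Define
$$G(Z,s)=\sum_i\chi_i(Z,s)\,G_{\nu_{X_i,r_i}}(T_{X_i,r_i}Z).$$
By Lemma \ref{potential}, $G$ is bounded. It satisfies (i), because $\partial_t$ acts only on the functions $\chi_i$.

Consider boxes at points of $\cS$ whose radii tend to $0$. In their coordinates, the relevant points $X_i$ approach $\{w=0\}$, by Lemma \ref{singconv}. By Lemma \ref{potential}, a subsequence of the functions $G$ converges smoothly to a limit of the form $\sum_i\chi_i^\infty\,G_\cC(0,w/t_i)$, with $t_i$ comparable to $1$. For small $|w|$ this limit equals
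\begin{equation}\label{limitG}
q(w)\,U_\infty(u,w,t),\qquad\text{where } C^{-1}\le U_\infty\le C.
\end{equation}
Hence there is $c_0>0$ such that the Morse lemma with parameters applies in every box of size $c_0$, once $r$ is small. It gives
\begin{equation}\label{morse}
G=q(\phi(u,w,t))+h(u,t),
\end{equation}
with $\phi$ as in (ii) and $h$ bounded. This remains true, with the same $c_0$, if an $\ve$-small function is added to $G$. Such a change also preserves (i).

\medskip
\noindent\textit{Step 2: The critical values.}
We claim that (i) and \eqref{morse} imply
\begin{equation}\label{hsmall}
|h|\le C\ve.
\end{equation}
Fix $(u,t)$. By Lemma \ref{singconv}, Corollary \ref{flatness}(ii) and Theorem \ref{reifenberg}, the set $T_{X,r}(\cS)$ contains a point $p=(u,w)$ with $w=o(1)$. At scale $\sqrt\ve$ around $p$, the set $\Sigma_{X,r}$ is close to a model that is singular at $p$. Such a model spans $\R^{n+1}$. So there are $p_1,\dots,p_{n+1}\in\Sigma_{X,r}$ with
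$$|p_j-p|\le C\sqrt\ve,\qquad|\det(p_1-p,\dots,p_{n+1}-p)|\geq c\,\ve^{(n+1)/2}.$$
By (i) and Taylor's formula, the spatial gradient of $G$ satisfies $|\langle\nabla G(p,t),p_j-p\rangle|\le C\ve$ for all $j$. Thus $|\nabla G(p,t)|\le C\sqrt\ve$. By \eqref{morse}, $|\nabla_wG|$ is comparable to $|\phi|$, so $|q(\phi(p,t))|\le C\ve$. Since $|G(p,t)|\le C\ve$, this proves \eqref{hsmall}. By \eqref{interp}, $h$ is $\ve$-small.

\medskip
\noindent\textit{Step 3: Removing the critical values.}
In a box of size $c_0$, consider the correction
$$G\longmapsto G-\chi(u,w,t)\,h(u,t),$$
where $\chi$ is a fixed cutoff supported in the box and equal to $1$ in the box of size $c_0/2$. This changes $G$ by an $\ve$-small function.

Call a point \emph{settled} if the set $\{G=0,\ \nabla G=0\}$ contains a smooth $(n-2)$-dimensional manifold through it. This notion does not depend on coordinates. In any box, the set $\{\nabla G=0\}$ is contained in the $(n-2)$-dimensional graph $\{\phi=0\}$. So a point of the box is settled if and only if it lies on that graph and $h$ vanishes near its coordinates $(u,t)$. It follows that a correction does not change $G$ near points that are already settled. Moreover, it settles all the points of the graph in the box of size $c_0/2$.

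Choose a locally finite family of boxes of size $c_0$ such that the concentric boxes of size $c_0/10$ cover all pairs $(X,r)$ with $X\in\cS$ and $r$ small, and such that each box meets a bounded number of others. Divide the family into a bounded number of classes of pairwise disjoint boxes. Apply the corrections one class at a time, recomputing \eqref{morse} after each class. Step 2 applies at each stage, so the total change is $\ve$-small. For the final function $G$ we have $h=0$ in the half-size box of each member of the family. This gives (i) and (ii) for a suitable $c_1$.

\medskip
\noindent\textit{Step 4: Distance to the support.}
On $\Sigma_{X,r}$ we have $|q(\phi)|\le C\ve$. Since
\begin{equation}\label{distq}
\dist(w,\{q=0\})\le\big||y|-|v|\big|\le\min\big\{|q(w)|^{1/2},\ |q(w)|/|w|\big\},
\end{equation}
the first half of (iii) follows.

Now let $Y$ be a zero of $G(\cdot,t)$ in the box of half the size, and let $\rho=\dist(Y,\Sigma_{X,r})$. By \eqref{limitG}, $\rho=o(1)$. Suppose that $\rho/\sqrt\ve\to\infty$ along a sequence of boxes whose radii tend to $0$. Rescale by $\rho$ around a point of $\Sigma_{X,r}$ nearest to $Y$. Along a subsequence, the rescaled supports converge to a model $M$. By (ii), the rescaled zero sets converge to an invertible affine image $M'$ of a model. The first half of (iii) gives $M\subset M'$, and the choice of $\rho$ gives $M\neq M'$. This is impossible. Indeed, each of these sets is the zero set of an irreducible polynomial of degree one or two that changes sign, so inclusion forces the two polynomials to be proportional. Hence $\rho\le C\sqrt\ve$.
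\end{proof}

\subsection{The motion of the zero set}

The zero set of $G$ approximates $\Sigma$ to within $\sqrt\ve$, but its speed is only about $\ve$. This is the source of the better exponent for $\cS$.

\begin{proposition}\label{singfield}
There are $c_2>0$, a smooth function $H$, and an $\ve$-small vector field $V^{\mathrm{sing}}$ on $\Omega=\{(Z,s):\dist(Z,\cS)<c_2s\}$, for small $s$, such that
\begin{equation}\label{transport}
\partial_sG+\langle V^{\mathrm{sing}},\nabla_ZG\rangle=HG.
\end{equation}
\end{proposition}

\begin{proof}
Equation \eqref{transport} is preserved by partitions of unity, so we may work in a single box. Let $g=\partial_tG$, computed at fixed $Z$. For each $t$ we use $(u,\phi)$ as spatial coordinates, and we write $\phi=(v,y)$, so that $G=y^2-|v|^2$. Cutting off $g$ and applying Theorem \ref{division}, we get
$$g=H_0G+R_0(u,v,t)+yR_1(u,v,t)$$
in a smaller box, with $H_0$, $R_0$ and $R_1$ bounded. By Proposition \ref{singprop}(i), $|R_0+yR_1|\le C\ve$ on the support.

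Let $B$ be a ball of small fixed radius in the variables $(u,v,t)$, centered at $(0,0,1)$, and let $m=\sup_B(|R_0|+|R_1|)$. By \eqref{interp}, the gradients of $R_0$ and $R_1$ on $B$ are at most $C_\eta m^{1-\eta}$. For $(u,v,t)\in B$, both points $(u,v,\pm|v|)$ are within $C\sqrt\ve$ of the support, by Proposition \ref{singprop}(iii). Taylor's formula at these two points, with a bounded second order remainder, gives
$$\big|R_0\pm|v|R_1\big|\le C\ve+C_\eta m^{1-\eta}\sqrt\ve\qquad\text{on }B.$$
By the gradient bound, there is a point of $B$ where $|R_0|+|R_1|\geq m/2$ and $|v|\geq c_\eta m^\eta$. At that point we obtain
$$m^{1+\eta}\le C_\eta\big(\ve+m^{1-\eta}\sqrt\ve\big).$$
So either $m\le C_\eta\ve^{1/(1+\eta)}$ or $m\le C_\eta\ve^{1/(4\eta)}$. Thus $m\preceq\ve$, and $R_0$ and $R_1$ are $\ve$-small on $B$.

Since $G=q(\phi)$, the function $g=\langle\nabla q(\phi),\partial_t\phi\rangle$ vanishes where $\phi=0$. Hence $R_0(u,0,t)=0$, and
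$$R_0=\langle v,P\rangle,\qquad\text{where }P(u,v,t)=\int_0^1\nabla_vR_0(u,\theta v,t)\,\de\theta.$$
The vector field $W=\frac12(0,P,-R_1)$, written in the coordinates $(u,v,y)$, is $\ve$-small. The derivative of $G$ along $W$ is $-R_0-yR_1=H_0G-g$. Returning to the variables $(Z,s)$ gives \eqref{transport}.
\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{flow}

\subsection{Gluing the approximations}\label{gluing}

\begin{proposition}\label{glue}
Let $0<\tau<\frac12$. There are $r_0>0$, closed sets $\Sigma_s\supset\cS_s$ for $0<s\le r_0$, and a smooth vector field $V(Z,s)$ supported in a fixed ball, with the following properties in a fixed neighborhood of $X_0$.
\begin{enumerate}[(i)]
\item $\Sigma_s$ is locally equivalent to a model by smooth diffeomorphisms, and $\cS_s$ is its singular set.
\item $\Sigma_s\to\Sigma$ and $\cS_s\to\cS$ as $s\to0$.
\item The flow of $\de Z/\de s=V(Z,s)$ carries $\Sigma_{r_0}$ to $\Sigma_s$ and $\cS_{r_0}$ to $\cS_s$.
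\item For every $k\geq0$, we have $s^k|\nabla_Z^kV|\preceq\ve(s)^\tau$ everywhere, and $s^k|\nabla_Z^kV|\preceq\ve(s)$ on $\cS_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\delta=\ve^\tau$. Let $G$, $c_2$ and $\Omega$ be as in Section \ref{singular}, with $c_2$ so small that Proposition \ref{singprop}(iii) applies throughout $\Omega$. If $\cS=\varnothing$, take $\Omega=\varnothing$ and $c_2=1$. We work in
$$N=\{(Z,s):\dist(Z,\Sigma)<c_3s\},$$
where $c_3$ is much smaller than $c_2/A$, and $A$ is the constant of Proposition \ref{flatprop}.

Let $N'$ be the part of $N$ where $\dist(Z,\cS)>c_2s/4$. Cover $N'$, with bounded overlap, by balls $U_i$, $i\geq1$, in the variables $(Z,s)$, with centers $(X_i,s_i)$, $X_i\in\Sigma$, and radii comparable to $c_3s_i$. Apply Proposition \ref{flatprop} at $X_i$ with radius $c_2s_i/(8A)$. This gives a smooth graph $\Gamma_i$, independent of $s$, that extends well beyond $U_i$. There, $\Gamma_i$ and $\Sigma$ lie within $C\delta s$ of each other. Let $d_i$ be a signed distance to $\Gamma_i$. For small $c_3$, the functions $d_i/s$ form a bounded family on the balls $2U_i$.

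On $\Omega\cap N'$ we have $s|\nabla_ZG|\geq c$, by Proposition \ref{singprop}(ii). So $\{G(\cdot,s)=0\}$ is a smooth hypersurface there. By \eqref{distq}, $\Sigma$ lies within $C\ve s$ of it. Let $d_0(\cdot,s)$ be a local signed distance to this hypersurface. Then $d_0/s$ is bounded as well.

Where two of these hypersurfaces are both defined, at least one of them is some $\Gamma_i$ with $i\geq1$. Every point of that $\Gamma_i$ is within $C\delta s$ of $\Sigma$, and hence within $C\delta s$ of the other hypersurface. Both are graphs with curvature at most $C/s$. So $|d_i-d_j|\le C\delta s$ for one choice of signs, and by \eqref{interp},
\begin{equation}\label{didj}
(d_i-d_j)/s\ \text{ is $\delta$-small}.
\end{equation}

Take a bounded partition of unity $\{\chi_i\}_{i\geq0}$ on $N$, with $\chi_i$ supported in $2U_i$ for $i\geq1$. Choose it so that $\chi_0$ is supported in $\Omega$ and $\chi_0=1$ where $\dist(Z,\cS)\le c_2s/2$. Near each point of $N'$, choose the signs consistently and set $d=\sum_i\chi_id_i$. This function is well defined up to sign. Define
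$$\cZ=\{(Z,s)\in N':d=0\}\ \cup\ \{(Z,s)\in N:G=0,\ \dist(Z,\cS)<c_2s/2\}.$$
The two descriptions agree where both apply. Let $\Sigma_s$ be the slice of $\cZ$ at scale $s$.

By \eqref{didj}, near each point of $N'$ the function $(d-d_i)/s$ is $\delta$-small for some $i\geq1$. So $\Sigma_s$ is a smooth hypersurface there, and it is $C\delta s$-close to $\Gamma_i$. Elsewhere $\Sigma_s$ is described by Proposition \ref{singprop}, and its singular set $\cS_s$ is given by $\phi=0$. Thus $\Sigma_s$ and $\Sigma$ lie within $C\delta s$ of each other. In particular, $\cZ$ stays away from the boundary of $N$ and is relatively closed. By Lemma \ref{singconv}, $\cS_s$ and $\cS$ lie within $o(s)$ of each other. This proves (i) and (ii).

On $N'$ define
$$V^{\mathrm{reg}}=-\partial_sd\,\frac{\nabla_Zd}{|\nabla_Zd|^2}.$$
This does not depend on the sign of $d$. It is $\delta$-small, because $\partial_sd=\partial_s(d-d_i)$ for $i\geq1$. The field $\partial_s+V^{\mathrm{reg}}$ is tangent to $\cZ$. Using a bounded cutoff, let $V$ be a convex combination of $V^{\mathrm{sing}}$ and $V^{\mathrm{reg}}$ that equals the first where $\dist(Z,\cS)\le c_2s/4$ and the second where $\dist(Z,\cS)\geq c_2s/2$. Then cut $V$ off near the boundary of $N$ and outside a neighborhood of $X_0$. This field satisfies (iv).

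Near the sets $\cS_s$, equation \eqref{transport} is a linear equation for $G$ along trajectories, so the flow preserves $\{G=0\}$. Elsewhere $\cZ$ is a smooth hypersurface and $\partial_s+V$ is tangent to it. So the flow preserves $\cZ$. Since it consists of diffeomorphisms, it also matches the singular sets of the slices. For small $r_0$ we have $|V|\le\frac14$, so trajectories that start near $X_0$ never reach the region of the last cutoff. This proves (iii).
\end{proof}

\subsection{The limit map}

Fix $X_0\in\Sigma$. Under the hypotheses of Theorem \ref{thm2} or Theorem \ref{thm3}, we may enlarge $\vartheta$ so that it also controls the modulus of continuity of $\Lambda$ near $X_0$. Lemma \ref{defect} then provides a defect, and Proposition \ref{glue} applies.

Let $\Psi_s$ be the flow of $V$ from time $r_0$ to time $s$. Since $|V|\le\frac14$, the maps $\Psi_s$ converge uniformly as $s\to0$ to a continuous map $\Psi$, which is the identity outside a compact set. By Proposition \ref{glue}(ii) and (iii),
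\begin{equation}\label{image}
\Psi(\Sigma_{r_0})=\Sigma\quad\text{and}\quad\Psi(\cS_{r_0})=\cS\qquad\text{near }X_0.
\end{equation}
In view of Proposition \ref{glue}(i), it only remains to determine the regularity of $\Psi$.

\begin{proof}[Proof of Theorem \ref{thm3}]
For each $\eta\in(0,1)$ we have $|\nabla V|\le\eta/s+C_\eta$. Let $x\neq x'$, and let $\ell(s)=|\Psi_s(x)-\Psi_s(x')|$. Then $|\ell'|\le\frac12$, and Gronwall's inequality gives
$$c_\eta s^\eta|x-x'|\le\ell(s)\le C_\eta s^{-\eta}|x-x'|.$$
If $|x-x'|<r_0$, the lower bound shows that $\ell(s_1)=s_1$ for some $s_1\in(0,r_0)$. Then $s_1/2\le\ell(0)\le3s_1/2$, and the two bounds at $s=s_1$ give
$$c_\eta|x-x'|^{1/(1-\eta)}\le|\Psi(x)-\Psi(x')|\le C_\eta|x-x'|^{1/(1+\eta)}.$$
If $|x-x'|\geq r_0$, then $\ell(0)$ is comparable to $|x-x'|$. So $\Psi$ is injective and proper, and by invariance of domain it is a homeomorphism. It has the stated H\"older continuity, as does its inverse.

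Under the logarithmic hypothesis, take $\ve(r)=|\log r|^{-p'}$ with $2<p'<p$, and take $\tau<\frac12$ with $p'\tau>1$. Then $\int_0^{r_0}\|\nabla V(\cdot,s)\|_\infty\,\de s<\infty$. By the equation $\partial_sD\Psi_s=\nabla V\,D\Psi_s$, the matrices $D\Psi_s$ and their inverses converge uniformly. So $\Psi$ is a $C^1$ diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume \eqref{density}, and let $0<\gamma<a/2$. Choose $b<a$ and $\tau<\frac12$ with $\gamma<b\tau$, and take $\ve(r)=r^b$. Proposition \ref{glue}(iv) gives
\begin{equation}\label{Vbounds}
|\nabla V|\le Cs^{\gamma-1},\qquad|\nabla^2V|\le Cs^{\gamma-2}.
\end{equation}
As in the previous proof, $\Psi$ is a $C^1$ diffeomorphism. Differentiating the flow once and twice in space, and applying Gronwall's inequality along each trajectory, we get
\begin{equation}\label{Psibounds}
|D\Psi_s-D\Psi|\le Cs^\gamma,\qquad|D^2\Psi_s|\le Cs^{\gamma-1}.
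\end{equation}
Taking $s=|x-x'|$, we obtain $|D\Psi(x)-D\Psi(x')|\le C|x-x'|^\gamma$ for $|x-x'|\le r_0$. This proves (i).

Now let $0<\gamma<a$, and choose $b\in(\gamma,a)$. Trajectories that start on $\cS_{r_0}$ stay on the sets $\cS_s$. Along them, \eqref{Vbounds} holds with this larger $\gamma$, by the second estimate in Proposition \ref{glue}(iv). So \eqref{Psibounds} holds with this $\gamma$ at the points of $\cS_{r_0}$. Nearby points of the smooth manifold $\cS_{r_0}$ can be joined within it by a path of length comparable to their distance. The same choice of $s$ therefore shows that $D\Psi$ is $\gamma$-H\"older on $\cS_{r_0}$. Together with \eqref{image}, this proves (ii).

By (i), the sets $\Sigma_{X,r}$ converge as $r\to0$, for every $X\in\Sigma$. By Lemma \ref{compactness}, every subsequential limit of $\nu_{X,r}$ is the surface measure of the limit set. This proves (iii).

Under \eqref{doubling} the proof is the same, with $b<a/(1+a)$.
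\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $\cS\neq\varnothing$. By Theorem \ref{thm3}, $\cS$ is a topological manifold of dimension $n-3$, so $\cH^{n-3}(\cS)>0$. Moreover, removing $\cS$ disconnects every small neighborhood in $\Sigma$ of a singular point, since the corresponding statement holds for $\cC$. A connected $n$-manifold cannot be disconnected by a closed set of topological dimension $n-3$. So $\Sigma$ is not a manifold.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{converse}

Theorem \ref{thm2} shows that (i) implies (ii). Assume (ii). We construct $\Lambda$ and $\mu$ satisfying \eqref{density} with $\vartheta(r)=r^{\gamma/2}$, which implies \eqref{doubling} with the same rate.

At each $P\in\cS$, the tangent cone of $\Sigma$ is an invertible linear image of $\cC$. So it is the zero set of a unique quadratic form whose matrix $A_P$ has norm $1$, one positive eigenvalue, three negative eigenvalues and a kernel of dimension $n-3$. Let $\Pi_P$ be the orthogonal projection onto that kernel, and set
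$$\Lambda(P)=\big((A_P^2)^{1/2}+\Pi_P\big)^{-1/2}.$$
The charts in (ii) show that $P\mapsto A_P$ is locally $\gamma$-H\"older on $\cS$. Since $A_P$ has constant rank, the same is true of $\Lambda$. The nonzero eigenvalues of $\Lambda(P)A_P\Lambda(P)$ are $1,-1,-1,-1$. Thus $\Lambda(P)^{-1}$ maps the tangent cone at $P$ onto a model.

Extend $\Lambda$ from the closed set $\cS$ to a locally $\gamma$-H\"older map on $\R^{n+1}$ by Whitney's construction. The extension is positive definite, because its values are convex combinations of the given ones. If $\cS=\varnothing$, take $\Lambda=\mathrm{Id}$. For $X\in\Sigma\setminus\cS$, let $J(X)$ be the Jacobian of $\Lambda(X)^{-1}$ on the tangent plane of $\Sigma$ at $X$. Define
$$\mu=J\,\cH^n\mres\Sigma.$$
This is a Radon measure with support $\Sigma$. Let $X$ belong to a compact subset of $\Sigma$, and let $r$ be small.

Suppose first that $\dist(X,\cS)\geq\sqrt r$. In $B(X,Cr)$, the set $\Sigma$ is a graph whose tangent planes vary by $O(r^\gamma+\sqrt r)$, and $\Lambda$ varies by $O(r^\gamma)$. The area formula gives $\Theta_\Lambda(X,r)=1+O(r^{\gamma/2})$.

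Suppose now that $|X-P|<\sqrt r$ for some $P\in\cS$. Let $\Phi$ be a chart with $\Phi(0)=P$ that maps $\cC$ locally onto $\Sigma$. The map
$$x\longmapsto\Lambda(P)^{-1}\Big(\Phi\big(D\Phi(0)^{-1}\Lambda(P)x\big)-P\Big)$$
sends a model locally onto $\Lambda(P)^{-1}(\Sigma-P)$. On $B(0,C\sqrt r)$ its differential is $\mathrm{Id}+O(r^{\gamma/2})$, so it changes distances and areas by factors $1+O(r^{\gamma/2})$. Also, $\Lambda=\Lambda(P)+O(r^{\gamma/2})$ on $B(P,C\sqrt r)$. Since the surface measure of a model satisfies \eqref{uniform}, we again get $\Theta_\Lambda(X,r)=1+O(r^{\gamma/2})$. This completes the proof. \qed

\begin{remark}
If every singular tangent cone of $\Sigma$ is congruent to $\cC$, the last argument works with $\Lambda=\mathrm{Id}$. By Lemma \ref{compactness}, this condition is also necessary when $\Lambda=\mathrm{Id}$. So the supports of the H\"older asymptotically optimally doubling measures of \cite{DKT01} in codimension one are exactly the sets in Theorem \ref{thm1}(ii) whose singular tangent cones are congruent to $\cC$.
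\end{remark}

\end{document}
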